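# Directed Deadline TSP: A Constant-Factor Approximation in Pseudo-Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** In Deadline TSP, a vehicle leaves a root and collects the prize of every customer it reaches by that customer's deadline. The best published polynomial-time approximation ratio is $O(\sqrt{\log n/\log\log n})$, due to Zhao and Xiao. Friggstad and Swamy obtained a constant ratio on undirected metrics in time $n^{O(\log(n d_{\max}))}$, where $d_{\max}$ bounds the integer distances, and raised the possibility of a constant ratio in polynomial time.

We give a randomized $O(1)$-approximation for Deadline TSP on *directed* graphs, in time polynomial in $n$ and the largest deadline. This is polynomial time whenever the arc lengths are polynomially bounded integers. The algorithm also handles release times. With $\rho$ distinct release times and arbitrary deadlines, its ratio is $O(1+\log\rho/\log\log n)$, which is constant for polylogarithmic $\rho$. The case of exponentially large lengths remains open.

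## 1 Introduction

We study vehicle routing under hard time constraints. The input is a directed graph with nonnegative integer arc lengths, a root $r$, and a set of customers located at vertices. Customer $v$ has a prize and an integer window $[R_v,D_v]\subseteq[0,D]$. A vehicle starts at $r$ at time $0$ and may wait anywhere. It earns the prize of $v$, once, if it is at $v$ during the window. Maximizing the total prize is *orienteering with time windows*. The case in which all release times $R_v$ are zero is *Deadline TSP*.

Think of a courier on one-way streets whose parcels are due at different times. An urgent parcel can be delivered only early in the day, but a parcel due in the evening can be delivered during any stretch of the day. If the stretches are optimized separately, they may all claim the same evening parcels. If they are optimized one after another, the choice of where each stretch ends affects all the later ones.

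Friggstad and Swamy [FS21] showed that logarithmically many stretches suffice, and they avoid the double counting by guessing all the endpoints. Each guess costs a factor of $n$ in the running time. Our task is to avoid these guesses without losing more than a constant factor.

**Our Results.** We give a randomized $O(1)$-approximation for directed Deadline TSP in time $\mathrm{poly}(n,D)$ (Theorem 3.1). Without release times, we may cap $D$ at $n$ times the largest finite distance. The algorithm therefore runs in polynomial time on unweighted digraphs, and on all digraphs with polynomially bounded integer lengths.

More generally, with $\rho$ distinct release times the ratio is $O(1+\log\rho/\log\log n)$. For polynomially bounded data, this improves on the bound of [ZX26] whenever $\log\rho=o(\sqrt{\log n\log\log n})$. We also obtain a constant ratio when each prize is an arbitrary nonincreasing function of the arrival time (Appendix A).

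The main step is an algorithm that competes, within a constant factor, with routes made of $m$ stretches. It runs in time $2^{O(m^2\log m)}\mathrm{poly}(n,D)$ (Theorem 2.1), and rests on the following dichotomy:

> For each part of the route, repeatedly find a good solution that avoids the customers used so far. If this succeeds many times, one of the solutions barely conflicts with the rest of the route. If it fails, the few customers used so far include many customers of the optimum. A random one of them is then a place where the optimal route can be cut.

The second case uses the fact that a customer is both a prize and a location. It replaces a guess among $n$ vertices by a guess whose success probability depends only on $m$. To keep the loss from compounding in the recursion, we leave some stretches unfilled until we know which customers they must avoid.

The running time is polynomial in $D$, not in $\log D$. We do not resolve whether a constant ratio is possible in polynomial time when lengths are exponentially large. We have not tried to optimize the constant.

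**Related Work.** Blum et al. [BCK+07] gave the first constant-factor approximation for orienteering on undirected metrics. Bansal et al. [BBCM04] obtained ratios $O(\log n)$ for Deadline TSP and $O(\log^2 n)$ for time windows. The constant-factor algorithm of Friggstad and Swamy [FS21] takes time $n^{O(\log(nd_{\max}))}$ and also covers nonincreasing prizes. Ren and Salavatipour [RS24] built on it to get approximation schemes in doubling metrics.

For directed graphs, polylogarithmic ratios were given by Nagarajan and Ravi [NR11] and by Chekuri, Korula and Pál [CKP12]. Chekuri and Pál [CP05] obtained a logarithmic ratio for submodular prizes with time windows in quasi-polynomial time, and Belgi and Nutov [BN26] recently achieved this in polynomial time. Zhao and Xiao [ZX26] gave a constant ratio for directed orienteering and an $O(\sqrt{\log n/\log\log n})$ ratio for time windows. The latter is also the best published polynomial-time bound for Deadline TSP. They further showed that unrestricted windows admit no polynomial-time constant ratio unless $\mathrm{P}=\mathrm{NP}$.

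Several of our ingredients are known. Lemma 3.2 adapts the shortcutting argument of [FS21], and Lemma 3.3 is a higher-arity version of the decomposition in [BBCM04]. Lemma 2.2 is the usual greedy analysis [FNW78]. Keeping a few partial solutions, one of which avoids any small set, is the idea behind representative families [Mon85]. The only result we use without proof is the following.

**Theorem 1.1** ([ZX26, Theorem 1]). *There are an absolute integer $\alpha\ge1$ and a deterministic polynomial-time algorithm with the following guarantee. Given a digraph with nonnegative lengths and vertex prizes, vertices $u,u'$, and a budget at least the distance from $u$ to $u'$, it returns a $u$–$u'$ walk within the budget whose prize is at least $1/\alpha$ of the maximum.*

**Notation.** Let $d$ denote shortest-path distance, $n$ the number of vertices, and $N=\max\{16,n(D+1)\}$. Put $\gamma=1/(\alpha+1)$. Customers at the same place are treated as distinct vertices at distance zero. Until Appendix A, all prizes are one.

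A *state* is a pair $(v,t)$ with $t\in\{0,\dots,D\}$. Write $(v,t)\preceq(v',t')$ if $t'\ge t+d(v,v')$. This relation is transitive. A *route* is a sequence of states increasing under $\preceq$. It *serves* $v$ if it contains a state $(v,t)$ with $t\in[R_v,D_v]$. Since the data are integral, integer times lose nothing.

A *schedule* is a route $\tau=(y_1,t_1),\dots,(y_k,t_k)$ whose states, called *visits*, are at distinct customers. We also write $\tau$ for its set of customers. We write $x\preceq\tau\preceq x'$ if $x\preceq(y_1,t_1)$ and $(y_k,t_k)\preceq x'$. For $i\le j$, the *excess* between visits $i$ and $j$ is
$$\mathrm{exc}(i,j)=t_j-t_i-d(y_i,y_j)\ge0 .$$
By the triangle inequality, the excess cannot decrease when the interval $[i,j]$ is enlarged.

The schedule $\tau$ is *safe* if
$$R_{y_j}\le t_1\qquad\text{and}\qquad t_k-d(y_j,y_k)\le D_{y_j}\qquad\text{for all }j.$$
It is *$m$-safe* if it can be cut into at most $m$ consecutive safe schedules, called *runs*.

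**Fact 1.2.** *Every subsequence of a safe schedule is safe. A schedule is safe if the window of each of its customers contains $[t_1,t_k]$.*

For the first statement, note that $j\le l\le k$ implies $t_l-d(y_j,y_l)\le t_k-d(y_l,y_k)-d(y_j,y_l)\le t_k-d(y_j,y_k)$. The second is immediate.

## 2 Orienteering with Few Safe Runs

This section treats arbitrary windows, but competes only with schedules that have few runs.

**Theorem 2.1.** *Given a set $U$ of customers, states $x_0\preceq x_0'$ and an integer $m\ge2$, a randomized algorithm running in time $2^{O(m^2\log m)}N^{O(1)}$ returns a route from $x_0$ to $x_0'$. Let $\sigma$ be a largest $m$-safe schedule on $U$ with $x_0\preceq\sigma\preceq x_0'$. With probability at least $1/2$, the route serves at least $\gamma|\sigma|/20$ customers of $U$.*

Assume that $\sigma$ is nonempty. We guess $\delta=|\sigma|$ by trying all values up to $n$. To avoid rounding, replace each customer of $U$ by
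$$M=14400(\alpha+1)m$$
copies at the same place and with the same window. From now on, $U$ and $\sigma$ refer to the copies. The schedule $\sigma$ visits all copies of a customer at the same time, so it is still $m$-safe. Set
$$W=|\sigma|=M\delta,\qquad \Delta=\frac{W}{80m}=180(\alpha+1)\delta .$$
Note that $2\delta=\gamma\Delta/90$ and $\Delta\ge360\delta$. It suffices to serve $\gamma W/20$ copies.

**Plans.** A *leg* $\lambda$ is a pair of states $(u,a)\preceq(u',b)$. A walk *fits* $\lambda$ if it goes from $u$ to $u'$ and has length at most $b-a$. The *safe set* of $\lambda$ is
$$S(\lambda)=\{v\in U: R_v\le a,\ \ b-d(v,u')\le D_v\}.$$
A vehicle that leaves $u$ at time $a$ and follows a fitting walk without waiting serves every customer of $S(\lambda)$ on that walk.

A *plan* $P$ from a state $x$ to a vertex $w$ consists of legs $(x_1,x_1'),\dots,(x_j,x_j')$ and a time $\mathrm{end}(P)$, with
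$$x\preceq x_1\preceq x_1'\preceq\dots\preceq x_j\preceq x_j'\preceq(w,\mathrm{end}(P)).$$
Each leg is either *open* or *closed*, and a closed leg comes with a fitting walk. The plan also has a *bank* $Z(P)\subseteq U$. Each banked customer must lie both on the walk and in the safe set of some closed leg. Thus a plan with no open legs gives a route that serves its bank.

The *direct plan* has no legs and goes straight to $w$. A plan $P_1$ from $x$ to $z$ and a plan $P_2$ from $(z,\mathrm{end}(P_1))$ to $w$ can be concatenated into a plan $P_1P_2$, whose bank is the union of the two banks. Plans that would end after time $D$ are discarded throughout.

The procedure $\mathsf{Close}(P,F)$ fills the open legs of $P$ while avoiding a set $F$. It first removes $F$ from the bank. Then, for each open leg $\lambda$ in turn, it applies Theorem 1.1 with prize one on the customers of $S(\lambda)$ that are neither in $F$ nor in the current bank. It closes $\lambda$ with the resulting walk and banks the prized customers on that walk. The end time does not change.

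To measure a plan against a schedule $\tau$, choose a fitting walk for each open leg. Count the distinct customers of $\tau$ that lie on the walk and in the safe set of some open leg. Let $o(P,\tau)$ be the largest possible count. For a set $B$ of *blocked* customers, define
$$\mathrm{val}(P,\tau,B)=|Z(P)\setminus B|+\gamma\,o(P,\tau).$$
The algorithm never computes this value. The discount $\gamma$ pays in advance for closing the open legs, as the next lemma shows.

**Lemma 2.2.** *If $B\supseteq F\cup\tau$, then the bank of $\mathsf{Close}(P,F)$ is disjoint from $F$ and has size at least $\mathrm{val}(P,\tau,B)-\gamma|F\cap\tau|$.*

**Proof.** Let $Z_0=Z(P)\setminus F$, and let $G$ be the set of newly banked customers. Partition the customers counted by $o(P,\tau)$ into sets $O_\lambda$, one for each open leg, so that $O_\lambda$ lies in $S(\lambda)$ and on a walk fitting $\lambda$. The call for $\lambda$ gains at least $|O_\lambda\setminus(F\cup Z_0\cup G)|/\alpha$ customers. Summing over the open legs gives
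$$\alpha|G|\ge o(P,\tau)-|F\cap\tau|-|Z_0\cap\tau|-|G|.$$
Hence $|G|\ge\gamma\big(o(P,\tau)-|F\cap\tau|-|Z_0\cap\tau|\big)$. Since $Z(P)\setminus B\subseteq Z_0\setminus\tau$, we also have $|Z_0|\ge|Z(P)\setminus B|+|Z_0\cap\tau|$. Adding the two bounds proves the lemma. ∎

**The Algorithm.** For every state $x=(u,a)$, vertex $w$ and *rank* $h\in\{0,\dots,81m\}$, we build a *menu* $\mathcal M(x,w,h)$ of plans from $x$ to $w$. Menus are built in increasing order of rank. Set
$$k_h=M^{2(81m-h)+1},\qquad s=\lceil c\,k_0M\ln(MN)\rceil,$$
where $c$ is a sufficiently large constant. The *candidates* for $(x,w,h)$ are the following plans from $x$ to $w$:

- every plan that has a single leg, which is open, and then goes straight to $w$;
- every concatenation $P_1P_2$ with $P_1\in\mathcal M(x,z,h_1)$ and $P_2\in\mathcal M((z,\mathrm{end}(P_1)),w,h_2)$, where $z$ is any vertex and $h_1+h_2\le h-1$.

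The candidates are not themselves placed on the menu, which is built as follows.

> 1. Add the direct plan.
>
> 2. For each *target* $q\in\{\delta,2\delta,\dots,W\}$, start with an empty *pool* $F_q$ and perform up to $k_h$ rounds. In a round, consider the candidates $P$ for which $\mathsf{Close}(P,F_q)$ has a bank of size at least $q$. If there are none, stop. Otherwise take one with the earliest end time, close it, and shrink its bank to exactly $q$ customers. Add this plan to the menu, and add its bank to $F_q$.
>
> 3. Draw $s$ independent uniform samples from each nonempty pool. Let $X$ be the set of all sampled customers.
>
> 4. For all $z_1,z_2,z_3,z_4\in X$ and $\xi\in\{0,1,2,4,\dots,2^{\lceil\log_2(D+1)\rceil}\}$, add the plan with one open leg from $(z_1,a_1)$ to $(z_3,b_1)$ that then goes straight to $w$. Here
> $$a_1=\max\{a+d(u,z_1),\,R_{z_4}\},\qquad b_1=a_1+d(z_1,z_2)+d(z_2,z_3)+\xi .$$
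>
> 5. For all $z\in X$ and $h_1,h_2\ge1$ with $h_1+h_2\le h$, add every concatenation $P_1P_2$ with $P_1\in\mathcal M(x,z,h_1)$ and $P_2\in\mathcal M((z,\mathrm{end}(P_1)),w,h_2)$.

Finally, write $x_0'=(w_0,b_0)$. We apply $\mathsf{Close}(\cdot,\emptyset)$ to every plan in $\bigcup_h\mathcal M(x_0,w_0,h)$ that ends by time $b_0$, and return the route with the largest bank. The output is always feasible.

**Claim 2.3.** *Every plan on a menu has a bank of size at most $81mW$. The algorithm runs in time $2^{O(m^2\log m)}N^{O(1)}$.*

**Proof.** By induction, a plan of rank $h$ has at most $2^h$ legs and a bank of size at most $\max\{1,h\}W$.

We have $k_0=2^{O(m\log m)}$ and $|X|\le Ms$. So there is a number $Q=2^{O(m\log m)}(\log N)^{O(1)}$ such that Steps 1, 2 and 4 together add at most $Q/2$ plans, and Step 5 has at most $Q/2$ choices of $(z,h_1,h_2)$. Menus of rank $0$ or $1$ have at most $Q$ plans. For $h\ge2$, induction bounds the menu size by
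$$\frac Q2+\frac Q2\,Q^{2h-2}\le Q^{2h-1}.$$
Thus every menu has size $2^{O(m^2\log m)}(\log N)^{O(m)}$.

There are $(MN)^{O(1)}$ menus, and each is built in time polynomial in $N$ and this size bound. To finish, use $(\log N)^{O(m)}\le 2^{O(m^2)}\,2^{O((\log\log N)^2)}\le2^{O(m^2)}N^{O(1)}$. ◀

We next specify what is needed from the samples. A *part* is a nonempty contiguous subsequence of $\sigma$. For a pool $F_q$ and a part $\tau$, list $F_q\cap\tau$ in the order of $\tau$, and define the following *critical sets*.

- If $|F_q\cap\tau|\ge3\Delta$, the customers in positions $\Delta+1,\dots,2\Delta$ of the list form a critical set.
- If $|\tau|\ge\Delta$ and $|F_q\cap\tau|\ge8|\tau|/9$, put $g=\lceil|\tau|/20\rceil$. Since $|\tau|\ge360$, the list has at least $9g$ customers. Cut its first $9g$ customers into consecutive groups $G_1,\dots,G_9$ of size $g$. Let $G^*$ consist of the $g$ customers among these with the largest release times, breaking ties in a fixed way. The sets $G_1,G_5,G_9,G^*$ are critical.

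**Claim 2.4.** *With probability at least $1/2$, for every menu, the sample $X$ meets every critical set of every pool of that menu.*

**Proof.** A pool and its critical sets are determined before its samples are drawn. Each critical set has at least $\delta$ customers, while $|F_q|\le k_0W=k_0M\delta$. So a critical set is missed with probability at most $(1-1/(k_0M))^s\le(MN)^{-c}$. There are $(MN)^{O(1)}$ choices of menu, target and part, and a union bound applies. ◀

Assume from now on that this event holds. Fix a division of $\sigma$ into at most $m$ runs. For a part $\tau$, let $\beta(\tau)$ be the number of runs it meets, minus one. Define
$$h(\tau)=\lfloor|\tau|/\Delta\rfloor+\beta(\tau),\qquad \theta(\tau)=\gamma\Big(\frac{|\tau|}{10}-4\Delta\beta(\tau)\Big).$$
Then $h(\tau)\le81m$. The heart of the analysis is that the menu contains a substitute for $\tau$, whichever small set of customers is blocked.

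**Lemma 2.5.** *Let $\tau$ be a part with $|\tau|\ge\Delta$, and let $h=h(\tau)$. Suppose that $x\preceq\tau\preceq(w,b)$, and that $B\supseteq\sigma$ has size at most $k_h\delta$. Then $\mathcal M(x,w,h)$ contains a plan $P$ with $\mathrm{end}(P)\le b$ and $\mathrm{val}(P,\tau,B)\ge\theta(\tau)$.*

We first deduce Theorem 2.1. Apply the lemma with $\tau=\sigma$ and $B=\sigma$, which is allowed because $W=M\delta\le k_h\delta$. Since $\beta(\sigma)<m$, we get a plan of value at least $\gamma(W/10-4\Delta m)=\gamma W/20$. By Lemma 2.2 with $F=\emptyset$, closing it banks at least that many copies, as required.

**Proof of Lemma 2.5.** We use induction on $h$. The first claim combines the inductive hypothesis for two halves of $\tau$.

**Claim 2.6.** *Cut $\tau$ after a visit $(z,t)$ into parts $\tau_1,\tau_2$, each of rank less than $h$. Let $B'\supseteq\sigma$ have size at most $(k_h+1)W$. Then there are $P_1\in\mathcal M(x,z,h(\tau_1))$ and $P_2\in\mathcal M((z,\mathrm{end}(P_1)),w,h(\tau_2))$ such that $P_1P_2$ ends by time $b$ and*
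$$\mathrm{val}(P_1P_2,\tau,B')\ge\theta(\tau_1)+\theta(\tau_2)-j\gamma\Delta/10,$$
*where $j$ is the number of the two parts that have fewer than $\Delta$ visits.*

**Proof.** Apply the inductive hypothesis to $\tau_1$, with final state $(z,t)$ and blocked set $B'$, to obtain $P_1$. As $\mathrm{end}(P_1)\le t$, we have $(z,\mathrm{end}(P_1))\preceq\tau_2\preceq(w,b)$. Apply the hypothesis to $\tau_2$, with blocked set $B'\cup Z(P_1)$, to obtain $P_2$. Both blocked sets are small enough, because Claim 2.3 and $k_h\ge M\ge82m$ give
$$|B'\cup Z(P_1)|\le(k_h+1+81m)W\le2k_hM\delta\le k_{h-1}\delta .$$
If a part $\tau_i$ has fewer than $\Delta$ visits, use the direct plan for it instead. That plan ends on time, and its value $0$ is at least $\theta(\tau_i)-\gamma\Delta/10$.

The two values add. The banked customers counted for $P_2$ lie outside $Z(P_1)$, and the customers counted by $o(P_1,\tau_1)$ and $o(P_2,\tau_2)$ lie in disjoint parts. ◀

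Write $\theta=\theta(\tau)$. If $\theta\le0$, the direct plan proves the lemma. Otherwise let $q$ be the multiple of $\delta$ with
$$\theta+\delta\le q<\theta+2\delta .$$
This is one of the targets, since $\theta\le W/20$.

Suppose first that all $k_h$ rounds for this target add a plan that ends by time $b$. The banks of these plans are pairwise disjoint, so one of them meets $B$ in at most $|B|/k_h\le\delta$ customers. That plan has value at least $q-\delta\ge\theta$, and we are done.

Otherwise, consider the first round that does not add such a plan, and let $F\subseteq F_q$ be the pool at the start of that round. A round always selects the earliest end time. So no candidate ending by time $b$ reaches a bank of size $q$ when closed against $F$. By Lemma 2.2, every candidate $P$ with $\mathrm{end}(P)\le b$ satisfies
$$\mathrm{val}(P,\tau,\sigma\cup F)-\gamma|F\cap\tau|<q<\theta+\gamma\Delta/90. \tag{1}$$
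We use (1) to show that the pool contains many customers of $\tau$. There are two cases.

**Claim 2.7.** *If $\beta(\tau)\ge1$, then Step 5 adds a plan as required by the lemma.*

**Proof.** Cut $\tau$ at the end of the first run that it meets. The two parts satisfy $\beta(\tau_1)+\beta(\tau_2)=\beta(\tau)-1$. Therefore
$$h(\tau_1)+h(\tau_2)\le h-1\qquad\text{and}\qquad\theta(\tau_1)+\theta(\tau_2)=\theta+4\gamma\Delta .$$
Apply Claim 2.6 with $B'=\sigma\cup F$, which has size at most $(k_h+1)W$. It gives a candidate that ends by time $b$ and has value at least $\theta+3.8\gamma\Delta$. Inequality (1) then forces $|F\cap\tau|>3\Delta$.

The sample $X$ therefore contains a customer $z$ in one of the positions $\Delta+1,\dots,2\Delta$ of $F_q\cap\tau$. Now cut $\tau$ after $z$ instead, and call the new parts $\tau_1',\tau_2'$. Both have at least $\Delta$ visits, and $\beta(\tau_1')+\beta(\tau_2')\le\beta(\tau)$. Hence their ranks are at least $1$ and sum to at most $h$, so each is less than $h$. Also $\theta(\tau_1')+\theta(\tau_2')\ge\theta$.

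Claim 2.6 with $B'=B$ gives a concatenation that ends by time $b$ and has value at least $\theta$. Since $z\in X$, Step 5 adds it to the menu. ◀

**Claim 2.8.** *If $\beta(\tau)=0$, then Step 4 adds a plan as required by the lemma.*

**Proof.** Here $\tau$ is safe by Fact 1.2, and $\theta=\gamma|\tau|/10$. Consider the candidate whose only leg goes from the first visit of $\tau$ to the last. It ends by time $b$, and $o(P,\tau)=|\tau|$. By (1) and $\Delta\le|\tau|$,
$$|\tau|-|F\cap\tau|<\frac{|\tau|}{10}+\frac{\Delta}{90}\le\frac{|\tau|}{9}.$$
So the groups $G_1,\dots,G_9$ and $G^*$ are defined, and $X$ contains customers $z_1\in G_1$, $z_2\in G_5$, $z_3\in G_9$ and $z_4\in G^*$.

Write $t(z)$ for the time at which $\tau$ visits $z$. Let $e_1$ be the excess of $\tau$ between $z_1$ and $z_2$, and let $e_2$ be its excess between $z_2$ and $z_3$. Step 4 offers a value $\xi$ with
$$\min\{e_1,e_2\}\le\xi\le2\min\{e_1,e_2\}\le e_1+e_2 .$$
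Let $P$ be the plan for these choices, and let $\lambda$ be its leg.

By safety, $R_{z_4}\le t(z_1)$. Together with $x\preceq\tau$, this gives $a_1\le t(z_1)$. Hence
$$b_1\le t(z_1)+d(z_1,z_2)+d(z_2,z_3)+e_1+e_2=t(z_3),$$
and $P$ ends by time $b$.

Of the two stretches from $z_1$ to $z_2$ and from $z_2$ to $z_3$, follow $\tau$ on the one with smaller excess, and take a shortest path on the other. This walk fits $\lambda$. It contains three whole groups, either $G_2,G_3,G_4$ or $G_6,G_7,G_8$. At least $2g$ customers of these groups lie outside $G^*$. Each such customer $y$ satisfies $R_y\le R_{z_4}\le a_1$. By Fact 1.2, it also satisfies
$$b_1-d(y,z_3)\le t(z_3)-d(y,z_3)\le D_y .$$
So $y\in S(\lambda)$. It follows that $o(P,\tau)\ge2g\ge|\tau|/10$, and $\mathrm{val}(P,\tau,B)\ge\theta$. ◀

Claims 2.7 and 2.8 complete the induction. (A part with $|\tau|\ge\Delta$ and rank $1$ has $\beta(\tau)=0$, so the base case uses no inductive hypothesis.) This proves Lemma 2.5, and with it Theorem 2.1. ∎

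## 3 Directed Deadline TSP and Release Times

We now remove the restriction on the number of runs.

**Theorem 3.1.** *Consider orienteering with time windows on a directed graph with integer lengths and windows, largest deadline $D$, and $\rho$ distinct release times. A randomized algorithm running in time $\mathrm{poly}(n,D)$ returns a route that, with probability at least $1-1/N$, is within a factor*
$$O\Big(1+\frac{\log\rho}{\log\log N}\Big)$$
*of optimal. In particular, directed Deadline TSP has an $O(1)$-approximation in time $\mathrm{poly}(n,D)$.*

We prove the theorem for unit prizes. Appendix A reduces general prizes to this case. Let $\mathsf{Opt}$ be the optimal value, and set $m=\max\{2,\lfloor(\log_2N)^{1/3}\rfloor\}$. For this $m$, Theorem 2.1 takes time $N^{O(1)}$. For $a<b$, define the customer sets
$$U^R(a,b)=\{v:a<R_v\le b\},\qquad U^D(a,b)=\{v:a\le D_v<b\}.$$
The algorithm returns the best route found by the following steps.

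> For every state $x'\succeq(r,0)$, apply Theorem 2.1 from $(r,0)$ to $x'$, with all customers.
>
> For each $*\in\{R,D\}$, build an acyclic graph on the states, with an arc from $(u,a)$ to $(u',b)$ whenever $a<b$ and $(u,a)\preceq(u',b)$. For each arc, apply Theorem 2.1 between its ends with the set $U^*(a,b)$. The weight of the arc is the number of customers of $U^*(a,b)$ served by the returned route. Find a heaviest path from $(r,0)$, and concatenate the routes of its arcs.

We repeat each application of Theorem 2.1 $O(\log N)$ times and keep the best outcome. Then, with probability at least $1-1/N$, all applications meet their guarantees. Along a path, the sets $U^*(a,b)$ are pairwise disjoint, so the concatenated route serves at least as many customers as the weight of the path. The total time is polynomial in $N$.

The analysis has two steps.

**Lemma 3.2.** *There is an $L$-safe schedule $\sigma$ with $(r,0)\preceq\sigma$ and $|\sigma|\ge\mathsf{Opt}/3$, where $L=O(\rho\log N)$.*

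**Lemma 3.3.** *Let $\sigma$ be an $L$-safe schedule with $(r,0)\preceq\sigma$, and let $K=\lceil\log_mL\rceil$. If all applications of Theorem 2.1 meet their guarantees, the algorithm serves at least $\gamma|\sigma|/(20(2K+3))$ customers.*

Together these give the ratio $60(\alpha+1)(2K+3)$. Since $\log m=\Theta(\log\log N)$, we have
$$K=O\Big(\frac{\log\rho+\log\log N}{\log\log N}\Big),$$
which proves Theorem 3.1. It remains to prove the two lemmas.

**Proof of Lemma 3.2.** From an optimal route, keep one in-window visit for each served customer. This gives a schedule $(y_1,t_1),(y_2,t_2),\dots$. Group its visits into *epochs*, according to the largest release time that does not exceed the time of the visit. There are at most $\rho$ epochs, and each is contiguous. Every customer in an epoch is released by the time of that epoch's first visit.

Define $X_1=X_2=0$ and $X_i=X_{i-1}+X_{i-2}+2$ for $i\ge3$. Cut each epoch into *segments* as follows. Segment $i$ starts at the first unused visit $p_i$, and ends at the last visit $q_i$ of the epoch with $\mathrm{exc}(p_i,q_i)\le X_i$. If another segment follows in the same epoch, then integrality gives
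$$\mathrm{exc}(p_i,p_{i+1})\ge X_i+1. \tag{2}$$
The numbers $X_i$ grow exponentially and no excess exceeds $D$, so each epoch has $O(\log N)$ segments.

In each epoch, keep the segments whose indices lie in the residue class modulo $3$ that contains the most visits. Move every visit of a kept segment $i$ earlier by $X_i$. At least $\mathsf{Opt}/3$ visits remain.

We first check that the result is a schedule reachable from $(r,0)$. Segments $1$ and $2$ do not move. For a kept segment $i\ge3$, apply (2) to segments $i-2$ and $i-1$:
$$t_{p_i}-X_i\ \ge\ t_{p_{i-2}}+d(y_{p_{i-2}},y_{p_{i-1}})+d(y_{p_{i-1}},y_{p_i})\ \ge\ t_{p_{i-2}}+d(y_{p_{i-2}},y_{p_i}). \tag{3}$$
So the moved segment is reachable from the original visit $p_{i-2}$. All previously kept visits precede $p_{i-2}$, and they have only moved earlier. The moved segment is therefore reachable from each of them, and from $(r,0)$.

Next we check that each kept segment is safe. By (3), it starts no earlier than the original first visit of its epoch, so the release condition holds. For a visit $j$ in segment $i$,
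$$(t_{q_i}-X_i)-d(y_j,y_{q_i})=t_j+\mathrm{exc}(j,q_i)-X_i\le t_j\le D_{y_j},$$
because $\mathrm{exc}(j,q_i)\le\mathrm{exc}(p_i,q_i)\le X_i$. The kept segments are the required runs. ∎

**Proof of Lemma 3.3.** For $\ell=0,\dots,K$, group the runs of $\sigma$ into consecutive *level-$\ell$ blocks* of $m^\ell$ runs each, where the last block may be shorter. A level-$\ell$ block with $\ell\ge1$ consists of at most $m$ blocks of level $\ell-1$. There is a single block of level $K$. The *span* of a block is the time interval from its first visit to its last.

We assign each visit $(y,t)$ to a class. If the window of $y$ contains the span of the level-$K$ block, the visit is *free*. Otherwise, let $\ell$ be the lowest level at which the window fails to contain the span $[a,b]$ of the visit's block. The class is $(\ell,R)$ if $R_y>a$, and $(\ell,D)$ otherwise.

Safety implies $R_y\le t\le D_y$, and also $a\le t\le b$. Thus a visit of class $(\ell,*)$ has $a<b$ and $y\in U^*(a,b)$. There are $2K+3$ classes, so one of them contains at least $|\sigma|/(2K+3)$ visits.

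If this is the free class, its visits form a safe schedule by Fact 1.2. The first step of the algorithm then serves at least $\gamma/20$ times as many customers.

Suppose instead that it is the class $(\ell,*)$. Within any level-$\ell$ block, the visits of this class form an $m$-safe schedule:

- If $\ell=0$, they form a subsequence of a safe run.
- If $\ell\ge1$, cut them according to the blocks of level $\ell-1$. By the minimality of $\ell$, each window contains the span of its own smaller block, so every piece is safe.

List the level-$\ell$ blocks that contain a visit of the class. Let $[a_i,b_i]$ be the span of the $i$th such block, and let $x_i$ be the last visit of that block. Put $x_0=(r,0)$ and $b_0=0$. Since $b_{i-1}\le a_i<b_i$, the states $x_0,x_1,x_2,\dots$ form a path in the graph for $*$.

The class visits in block $i$ form an $m$-safe schedule between $x_{i-1}$ and $x_i$. Their customers lie in $U^*(a_i,b_i)\subseteq U^*(b_{i-1},b_i)$. By Theorem 2.1, the arc from $x_{i-1}$ to $x_i$ has weight at least $\gamma/20$ times their number. Summing over $i$ proves the lemma. ∎

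## A Preprocessing the Prizes

**General prizes.** We use a standard rounding (compare [ZX26, Lemma 4]). Discard every customer with $d(r,v)>D_v$. Each remaining customer can be served on its own, so the largest remaining prize $p_{\max}$ is at most $\mathsf{Opt}$. We may assume $p_{\max}>0$.

Put $\eta=p_{\max}/(2n)$. Replace a customer of prize $p_v$ by $\lfloor p_v/\eta\rfloor$ unit customers at the same place and with the same window. This creates at most $2n^2$ customers and no new release times. An optimal route serves at least $\mathsf{Opt}/\eta-n\ge\mathsf{Opt}/(2\eta)$ unit customers. Conversely, a route that serves $k$ unit customers earns at least $k\eta$ in the original instance. So Theorem 3.1 extends to general prizes, at the cost of a factor of two.

**Time-dependent prizes.** Suppose that reaching $v$ for the first time at time $t$ earns $p_v(t)\ge0$, where $p_v$ is nonincreasing and given by a value oracle. This includes discounted rewards with a different discount factor at each vertex.

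Let $d_{\max}$ be the largest finite distance. Some optimal route never waits and makes all its first visits by time $D=nd_{\max}$. For each $t\in\{0,\dots,D\}$, place a customer at $v$ with window $[0,t]$. Give it prize $p_v(t)-p_v(t+1)$ if $t<D$, and prize $p_v(D)$ if $t=D$. The customers that can be served at $v$ by arriving at time $t$ have total prize exactly $p_v(t)$.

This is an instance of directed Deadline TSP with $n(D+1)$ customers. Theorem 3.1 therefore gives a randomized $O(1)$-approximation in time $\mathrm{poly}(n,d_{\max})$.
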